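\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{problem}[equation]{Problem}
\numberwithin{equation}{section}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Sym}{\operatorname{S}}
\newcommand{\Alt}{\operatorname{A}}
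\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Accessory base extensions]{Simplifying the general polynomial by accessory base extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{12F10, 11E72, 14E20, 12J20}
\keywords{Essential dimension, Hilbert's 13th problem, accessory irrationality, general sextic, wild inertia, chessboard complex}

\begin{abstract}
We prove that the general polynomial of degree $n$ still depends on at least $\lfloor (n+1)/2 \rfloor - m$ parameters after one has extracted arbitrarily many radicals and solved arbitrarily many auxiliary equations of degree $\le m$, where $m \ge 4$. If $n \ge 32$ is a power of $2$, it cannot be reduced to one parameter even if all equations of degree $\le n-2$ are regarded as solved.

We also show that the general sextic has essential dimension exactly $2$ over the maximal abelian extension of its field of coefficients. It follows that the abelian variant of Hilbert's 13th problem proposed by Chernousov, Gille and Reichstein has an affirmative answer for $\Sym_n$ if and only if $n \le 5$. These lower bounds all come from one criterion, which relates essential dimension after a base extension to the homology of a complex of $p$-subgroups.
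\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic zero. Let
\[ f_n(x) = x^n + a_1 x^{n-1} + \dots + a_n \]
be the general polynomial over $K_n = k(a_1, \dots, a_n)$, and let $\alpha_n \in H^1(K_n, \Sym_n)$ be its class. Our main result, proved in Sections~\ref{sect.chess} and~\ref{sect.sextic}, limits how far $f_n$ can be simplified by enlarging $K_n$.

\begin{thm} \label{thm1}
Let $L/K_n$ be a finite field extension and put $d = \ed((\alpha_n)_L)$.

\smallskip
(a) Suppose $L$ is obtained from $K_n$ by successively adjoining radicals and roots of polynomials of degree $\le m$, where $m \ge 4$. Then
\[ d \ge \Bigl\lfloor \frac{n+1}{2} \Bigr\rfloor - m . \]

(b) Suppose $L$ is as in (a), with $m = 2^r - 2$, where $r = 3$ or $r \ge 5$. If $n \ge 2^r$, then $d \ge 2$.

\smallskip
(c) Suppose $L/K_n$ is Galois and its Galois group has abelian Sylow $2$-subgroups. Then $d \ge \lfloor (n-3)/2 \rfloor$. Moreover, $d \ge 2$ for every $n \ge 6$.
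\end{thm}

For a finite group $G$ and $\beta \in H^1(L, G)$, the \emph{essential dimension} $\ed(\beta)$ is the least transcendence degree over $k$ of a subfield $k \subset L_0 \subset L$ to which $\beta$ descends. Thus $d$ is the least number of parameters to which $f_n$ can be reduced by a Tschirnhaus transformation with coefficients in $L$; see~\cite{br}. Classically, the elements of $L$ are called \emph{accessory irrationalities}; a modern account is in~\cite{fkw2}.

For $L = K_n$, Buhler and Reichstein~\cite{br} showed that $\lfloor n/2 \rfloor \le d \le n-3$ when $n \ge 5$. Part (a) says that auxiliary equations of degree $\le m$ take at most $m$ off their lower bound. There is no restriction on the number of these equations, on how they are nested, or on how many parameters they involve, and $m$ may grow linearly with $n$. In part (b) with $n = 2^r$, the auxiliary equations may have any degree up to $n - 2$.

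Part (c) is aimed at the following question of Chernousov, Gille and Reichstein~\cite[Problem 9.3]{cgr}.

\begin{problem} \label{prob}
Let $S$ be a finite group. Given a field $K/k$ and $\beta \in H^1(K, S)$, can one always achieve $\ed(\beta_L) \le 1$ with $L/K$ (i) abelian, or (ii) solvable?
\end{problem}

They showed that an affirmative answer to (i) for all $S$ would give $\cd(K_{ab}) \le 1$, where $K_{ab}$ is the maximal abelian extension of $K$. They also pointed out that the problem was open already for $\Sym_6$; see~\cite[Theorem 9.4 and Remark 9.6]{cgr}. By Theorem~\ref{thm1}, neither (i) nor (ii) holds in general. For (i) we obtain the answer for every symmetric group.

\begin{thm} \label{thm2}
(a) Problem~\ref{prob}(i) has an affirmative answer for $S = \Sym_n$ if and only if $n \le 5$.

\smallskip
(b) The essential dimension of $\alpha_6$ over $(K_6)_{ab}$ equals $2$.
\end{thm}

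The upper bounds here are essentially due to Klein~\cite{klein}. Part (b) says that his reduction of the sextic to two parameters cannot be improved by any abelian accessory extension.

Hilbert's 13th problem, in its algebraic form, asks for the least $d$ such that $f_n$ is split by a tower of extensions of essential dimension $\le d$. Reichstein and Scavia~\cite{rs} recently showed that $d = n - 2 - \lfloor \sqrt{n-2} \rfloor$ suffices for $n \ge 5$. It is not known whether $d = 1$ always suffices. We do not settle this, but we obtain a constraint on towers of arbitrary length.

\begin{cor} \label{cor.tower}
Let $m \ge 4$ and $0 \le d < \lfloor (n+1)/2 \rfloor - m$. Suppose $f_n$ splits over the top field of a tower $K_n = L_0 \subset L_1 \subset \dots \subset L_t$ of finite extensions of essential dimension $\le d$. Then at least two of the extensions $L_i/L_{i-1}$ are non-solvable of degree $> m$.
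\end{cor}

The closest earlier results known to us concern a single accessory extension of bounded degree. Farb and Wolfson~\cite{fw} proved, among other things, that the generic $\Alt_7$-torsor does not acquire essential dimension $1$ over an extension of degree $\le 6$. Shukla~\cite{shukla} bounds $\ed(\beta_L)$ from below, for $\beta$ generic, in terms of $[L:K]$ and the ranks of abelian subgroups. These bounds become vacuous as $[L:K]$ grows. Bounds that come from abelian subgroups or Sylow subgroups alone cannot give Theorem~\ref{thm1}(a), since torsors under such groups are split by radicals.

Our method is to follow wild inertia groups along a \emph{family} of $p$-adic absolute values. Certain commutators remain in the inertia group after the base extension. Two of them can lie in one inertia group only if they generate a $p$-group. As a result, the family cannot be pushed into a space of small dimension.

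Several ingredients have appeared elsewhere. Farb, Kisin and Wolfson~\cite{fkw1} used wild ramification in mixed characteristic, in a different way, to bound essential dimension at $p$. P\'al~\cite{pal} used the persistence of non-solvable decomposition groups to construct curves without solvable points. Topological dimension enters Burda's work on Klein's resolvent problem~\cite{burda}. Our families are modelled on Berkovich's embeddings of buildings into analytic spaces~\cite[Chapter 5]{berkovich}, the dimension estimate is a weak form of a theorem of Bieri and Groves~\cite{bg}, and our complexes are relatives of Quillen's $p$-subgroup complex~\cite{quillen}.

The general criterion is Theorem~\ref{thm.crit}. What it leaves open is described in Remark~\ref{rem.open}.

\section{Preliminaries on accessory extensions and absolute values}
\label{sect.prelim}

For $m \ge 4$, let $\cC_m$ be the class of finite groups all of whose non-abelian composition factors embed in $\Sym_m$. Thus $\cC_4$ is the class of solvable groups.

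\begin{lem} \label{lem.class}
The class $\cC_m$ contains $\Sym_m$ and is closed under subgroups, quotients and extensions.
\end{lem}

\begin{proof}
A simple subquotient of a finite group is a subquotient of one of its composition factors. So it suffices to show that a non-abelian simple subquotient $T$ of $\Sym_m$ embeds in $\Sym_m$. Choose $A \subset \Sym_m$ minimal among the subgroups that surject onto $T$. The stabilizer in $A$ of a letter moved by $A$ maps to a proper subgroup of $T$ of index $\le m$. The group $T$ acts faithfully on the cosets of this subgroup.
\end{proof}

Consequently, every finite group $D$ has a smallest normal subgroup $D^{[m]}$ with $D/D^{[m]} \in \cC_m$, and $D^{[m]}$ is perfect. For a field $K/k$, let $K^{[m]}$ be the compositum of the finite Galois extensions of $K$ with group in $\cC_m$. By Lemma~\ref{lem.class}, every finite Galois subextension of $K^{[m]}/K$ has its group in $\cC_m$, and $K^{[m]}$ has no non-trivial Galois extension with group in $\cC_m$. In particular, $K^{[m]}$ contains every field obtained from $K$ as in Theorem~\ref{thm1}(a).

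\smallskip
Fix a prime $p$. Extend the $p$-adic absolute value of $\bbQ$ to $k$, using the Gauss norm on a transcendence basis. Then $|k^*| = p^{\bbQ}$. Let $\cO$ be the valuation ring of $k$ and $\fm$ its maximal ideal. The field $\cO/\fm$ is algebraically closed of characteristic $p$.

For a field $F/k$, let $\Val(F)$ be the set of non-archimedean absolute values $F \to \bbR_{\ge 0}$ extending that of $k$, with the topology of pointwise convergence. Let a finite group $H$ act faithfully on $F$ by $k$-automorphisms. For $w \in \Val(F)$, the \emph{decomposition group} $\Dec_H(w)$ is the stabilizer of $w$. The \emph{inertia group} $\In_H(w)$ is the kernel of the action of $\Dec_H(w)$ on the residue field $\kappa(w)$. We use three standard facts; see~\cite[Chapter III]{endler} for the first two and \cite[VI.10.3]{bourbaki} for the third.

\smallskip
(V1) The map $\Val(F) \to \Val(F^H)$ is onto, and its fibers are the $H$-orbits. Every automorphism of $\kappa(w)$ over the residue field of $F^H$ is induced by an element of $\Dec_H(w)$.

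\smallskip
(V2) The group $\In_H(w)$ has a normal Sylow $p$-subgroup with abelian quotient. In particular, it is solvable, and its $p$-subgroups generate a $p$-group.

\smallskip
(V3) $\dim_{\bbQ} \bigl( (|F^*|_w/|k^*|) \otimes \bbQ \bigr) + \trdeg_{\cO/\fm} \kappa(w) \le \trdeg_k F$.

\smallskip
The next lemma identifies the part of an inertia group that survives a base extension. Let $E/K$ and $L/K$ be finite Galois extensions of a field $K/k$, with groups $G$ and $\Gamma$. Put $M = EL$. Restriction to $E$ identifies $H = \Gal(M/L)$ with a subgroup of $G$.

\begin{lem} \label{lem.survive}
Let $w \in \Val(M)$ and $v = w|_E$. Let $D$ be a subgroup of $\Dec_G(v)$, and let $P$ be a normal $p$-subgroup of $D$ contained in $\In_G(v)$.

\smallskip
(a) If $\Gamma \in \cC_m$, then $D^{[m]} \subset \Dec_H(w)$ and $[D^{[m]}, P] \subset \In_H(w)$.

\smallskip
(b) If $\Gamma$ has abelian Sylow $p$-subgroups and $D$ is a $p$-group, then $[D, P] \subset \In_H(w)$.
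\end{lem}

\begin{proof}
Let $\tilde G = \Gal(M/K)$, so that $H$ is the kernel of $\tilde G \to \Gamma$. Applying (V1) to $M/E$, we can correct any lift of an element of $\Dec_G(v)$ so that it fixes $w$. If the element lies in $\In_G(v)$, we can correct the lift further so that it acts trivially on $\kappa(w)$. Hence $\Dec_{\tilde G}(w) \to \Dec_G(v)$ and $\In_{\tilde G}(w) \to \In_G(v)$ are onto.

Let $\tilde D$ be the preimage of $D$ in $\Dec_{\tilde G}(w)$. The preimage of $P$ in $\In_{\tilde G}(w)$ is normal in $\tilde D$, and by (V2) it has a unique Sylow $p$-subgroup $\tilde P$. Thus $\tilde P$ is normal in $\tilde D$ and maps onto $P$.

(a) The group $\tilde D/(\tilde D \cap H)$ embeds in $\Gamma$. So the image of $\tilde D \cap H$ in $D$ is a normal subgroup with quotient in $\cC_m$, and therefore contains $D^{[m]}$. This gives the first inclusion. For the second, note that $[\tilde D \cap H, \tilde P]$ lies in $H \cap \tilde P \subset \In_H(w)$, and that its image in $G$ contains $[D^{[m]}, P]$.

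(b) A Sylow $p$-subgroup $T$ of $\tilde D$ contains $\tilde P$, maps onto $D$, and has abelian image in $\Gamma$. Hence $[T, \tilde P]$ lies in $H \cap \tilde P \subset \In_H(w)$. Its image in $G$ is $[D, P]$.
\end{proof}

\section{A homological lower bound}
\label{sect.crit}

Let $G$ be a finite group and $V$ a faithful finite-dimensional representation of $G$ over $k$. Put $E = k(V)$ and $K = E^G$, and let $\alpha \in H^1(K, G)$ be the class of $E/K$. For $G = \Sym_n$ and $V = k^n$ we recover $K_n$ and $\alpha_n$.

By a \emph{$p$-configuration} in $G$ we mean a non-empty finite family of subgroups
\[ 1 \ne Q_a \subset P_a \subset D_a \subset G \qquad (a \in I), \]
where $P_a$ is a normal $p$-subgroup of $D_a$. For $\emptyset \ne \sigma \subset I$, put $D_\sigma = \langle D_a : a \in \sigma \rangle$, and let $O_p(D_\sigma)$ be its largest normal $p$-subgroup. We define two simplicial complexes $\Sigma \subset \Sigma'$ with vertex set $I$:
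\begin{align*}
\sigma \in \Sigma \; &\iff \; P_a \subset O_p(D_\sigma) \text{ for every } a \in \sigma, \\
\sigma \in \Sigma' \; &\iff \; \langle Q_a : a \in \sigma \rangle \text{ is a $p$-group}.
\end{align*}
For $j \ge 1$, we call the configuration \emph{$j$-essential} if the map on reduced homology
\[ \tilde H_{j-1}(\Sigma; \bbQ) \lra \tilde H_{j-1}(\Sigma'; \bbQ) \]
is non-zero. Equivalently, the restriction map on $\tilde H^{j-1}$ is non-zero.

\begin{thm} \label{thm.crit}
Suppose we are given a $j$-essential $p$-configuration in $G$. Let $L/K$ be a finite Galois extension with group $\Gamma$.

\smallskip
(a) If $\Gamma \in \cC_m$ and $Q_a \subset [D_a^{[m]}, P_a]$ for every $a$, then $\ed(\alpha_L) \ge j+1$.

\smallskip
(b) If $\Gamma$ has abelian Sylow $p$-subgroups, and if $D_a$ is a $p$-group and $Q_a \subset [D_a, P_a]$ for every $a$, then $\ed(\alpha_L) \ge j$.
\end{thm}

In this section we realize the configuration by a contractible family of absolute values on $E$. The proof of the theorem is completed in Section~\ref{sect.proof}.

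A \emph{lattice} in $V$ is a finitely generated $\cO$-submodule that spans $V$. Since $\cO$ is a valuation ring, every lattice is the $\cO$-span of a basis.

\begin{lem} \label{lem.lattice}
Let $P$ be a normal $p$-subgroup of $D \subset G$. Then there is a $D$-invariant lattice $\Lambda \subset V$ such that $P$ acts trivially on $\Lambda/\fm \Lambda$.
\end{lem}

\begin{proof}
Let $J$ be the augmentation ideal of $\bbZ[P]$. Its image in $\bbF_p[P]$ is nilpotent, so $J^e \subset p\,\bbZ[P]$ for some $e \ge 1$. Choose $c \in \fm$ with $c^e = p$ and a $D$-invariant lattice $\Lambda_0$. Put
\[ \Lambda = \sum_{i=0}^{e-1} c^{-i} J^i \Lambda_0 . \]
This lattice is $D$-invariant because $D$ normalizes $J$. Since $c^{-e} J^e \Lambda_0 \subset \Lambda_0$, we have $J \Lambda \subset c \Lambda$.
\end{proof}

Let $X$ be the geometric realization of $\Sigma$, with barycentric coordinates $(x_a)_{a \in I}$, and let $CX \supset X$ be the cone over $X$. The closed sets
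\[ X_a = \{ x \in X : x_a \ge x_b \text{ for all } b \in I \} \]
cover $X$.

\begin{prop} \label{prop.family}
There is a continuous map $\nu \colon CX \to \Val(E)$ such that

\smallskip
(a) for every $x \in CX$, the group $\Dec_G(\nu(x))$ contains some $D_a$, and

\smallskip
(b) if $x \in X_a$, then $D_a \subset \Dec_G(\nu(x))$ and $P_a \subset \In_G(\nu(x))$.
\end{prop}

\begin{proof}
For each simplex $\sigma$ of $\Sigma$, let $\Lambda_\sigma$ be the lattice given by Lemma~\ref{lem.lattice} for $O_p(D_\sigma) \subset D_\sigma$. Let $\Lambda_\emptyset$ be a $G$-invariant lattice. Choose an $\cO$-basis $(b_{\sigma i})_i$ of each $\Lambda_\sigma$, including $\sigma = \emptyset$.

Subdivide $X$ barycentrically and label the apex of the cone by $\emptyset$. A point $x \in CX$ is then a family of real numbers $t_\sigma \ge 0$ with sum $1$, whose support $\mathcal S = \{ \sigma : t_\sigma > 0 \}$ is a chain. For $f \in k[V]$, expand
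\[ f \Bigl( \sum_{\sigma, i} z_{\sigma i} b_{\sigma i} \Bigr) = \sum_{\mathbf e} c_{\mathbf e} \prod_{\sigma, i} z_{\sigma i}^{e_{\sigma i}} \]
in independent variables $z_{\sigma i}$, and set
\[ |f|_x = \max_{\mathbf e} \; |c_{\mathbf e}| \prod_{\sigma, i} t_\sigma^{e_{\sigma i}} \qquad (\text{with } 0^0 = 1). \]
This is a continuous function of $x$.

Now fix $x$ and let $W = \bigoplus_{\sigma \in \mathcal S} V$, with coordinates $z_{\sigma i}$ dual to the chosen bases. The sum map $W \to V$ is surjective and $G$-equivariant, so it embeds $E$ equivariantly in $k(W)$. By construction, $|\cdot|_x$ is the restriction of the Gauss absolute value of $k(W)$ with $|z_{\sigma i}| = t_\sigma$. It therefore defines a point $\nu(x) \in \Val(E)$, and $\nu$ is continuous.

Suppose $g \in G$ preserves $\Lambda_\sigma$ for every $\sigma \in \mathcal S$. Then $g$ and $g^{-1}$ send each $z_{\sigma i}$ to an $\cO$-linear combination of the $z_{\sigma l}$. So neither increases the Gauss norm of a polynomial, and $g$ fixes $\nu(x)$.

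Suppose in addition that $g$ acts trivially on $\Lambda_\sigma/\fm\Lambda_\sigma$ for every $\sigma \in \mathcal S$. Then the inequality $|gh - h| < |h|$ holds for $h = z_{\sigma i}$. It follows for monomials, then for non-zero polynomials, and then for all $h \in k(W)^*$. Hence $g \in \In_G(\nu(x))$.

Since $\mathcal S$ is a chain, some $a \in I$ belongs to all of its non-empty members. Then $D_a$ preserves $\Lambda_\sigma$ for every $\sigma \in \mathcal S$, which proves (a). If $x \in X$, then $\emptyset \notin \mathcal S$, and the smallest member of $\mathcal S$ is $\{ a : x \in X_a \}$. So for $x \in X_a$ we have $D_a \subset D_\sigma$ and $P_a \subset O_p(D_\sigma)$ for every $\sigma \in \mathcal S$. This proves (b).
\end{proof}

\section{Proof of Theorem~\ref{thm.crit}}
\label{sect.proof}

In this section cohomology means \v Cech cohomology with rational coefficients. We need two facts from topology.

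\smallskip
(T1) If a finite group $\Theta$ acts on a compact Hausdorff space $Y$, then pull-back identifies $H^*(Y/\Theta)$ with $H^*(Y)^\Theta$; see~\cite[Theorem III.7.2]{bredon}. The same then holds for reduced cohomology.

\smallskip
(T2) If a compact set $Z \subset \bbR^N$ lies in a countable union of affine subspaces of dimension $\le \delta$, then $Z$ has covering dimension $\le \delta$. This follows from the sum theorem~\cite[Theorem III 2]{hw}. Hence $H^i(Z, Z') = 0$ for every closed $Z' \subset Z$ and every $i > \delta$.

\smallskip
Put $M = EL$, $H = \Gal(M/L) \subset G$ and $\Theta = \Gal(M/E)$. With $\nu$ as in Proposition~\ref{prop.family}, define
\[ Y = \{ (x, w) \in CX \times \Val(M) : w|_E = \nu(x) \} . \]
Let $\pi \colon Y \to CX$ be the projection, and set $Y' = \pi^{-1}(X)$ and $Y_a = \pi^{-1}(X_a)$.

\begin{lem} \label{lem.transfer}
The space $Y$ is compact. If $0 \ne c \in \tilde H^{j-1}(X)$, then $\pi^* c \in \tilde H^{j-1}(Y')$ does not extend to $Y$.
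\end{lem}

\begin{proof}
Each $f \in M$ satisfies an equation $f^r + c_1 f^{r-1} + \dots + c_r = 0$ with $c_i \in E$. For $(x, w) \in Y$ we have $|f|_w \le \max_i |c_i|_{\nu(x)}^{1/i}$, and the right-hand side is bounded on the compact space $CX$ by a constant $R_f$. Thus $Y$ is a subset of $CX \times \prod_{f \in M} [0, R_f]$. It is defined there by closed conditions, so it is compact.

By (V1), the induced map $Y/\Theta \to CX$ is a continuous bijection, hence a homeomorphism. Likewise $Y'/\Theta = X$. Suppose $\pi^* c$ extends to $Y$. After averaging, we may assume that the extension is $\Theta$-invariant. By (T1) it then comes from $\tilde H^{j-1}(CX) = 0$. So $\pi^* c = 0$, and (T1) applied to $Y'$ gives $c = 0$.
\end{proof}

Let $d = \ed(\alpha_L)$. Then $\alpha_L$ descends to a class over a subfield $L_0 \subset L$ of transcendence degree $d$. This class is represented by a homomorphism from the absolute Galois group of $L_0$ to $G$. Let $F$ be the fixed field of its kernel, taken inside an algebraic closure of $M$. Then $F/L_0$ is Galois and $FL = M$. Hence $F$ is an $H$-invariant subfield of $M$ on which $H$ acts faithfully, and $\trdeg_k F = d$.

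Put $\delta = d - 1$ in case (a) and $\delta = d$ in case (b). We must show that $\delta \ge j$.

\smallskip
{\it Step 1. For every $(x, w) \in Y$, the group $|F^*|_w/|k^*|$ has rational rank $\le \delta$.}

In case (b) this is immediate from (V3). In case (a), Proposition~\ref{prop.family}(a) and Lemma~\ref{lem.survive}(a), with $P = 1$, show that $\Dec_H(w|_F)$ contains some $D_a^{[m]}$. This group is perfect, and it is non-trivial because $Q_a \ne 1$. By (V2) it does not lie in $\In_H(w|_F)$, so it acts non-trivially on $\kappa(w|_F)$. Thus $\kappa(w|_F)$ is strictly larger than the algebraically closed field $\cO/\fm$, and so is transcendental over it. Now apply (V3).

\smallskip
{\it Step 2. There are $f_1, \dots, f_N \in F^*$ such that the map
\[ \phi \colon Y \to \bbR^N, \qquad \phi(x, w) = (\log_p |f_1|_w, \dots, \log_p |f_N|_w), \]
satisfies $\bigcap_{a \in \sigma} \phi(Y_a) = \emptyset$ for every non-empty $\sigma \subset I$ not in $\Sigma'$.}

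If $(x, w) \in Y_a$, then $Q_a \subset \In_H(w) \subset \In_H(w|_F)$, by Proposition~\ref{prop.family}(b) and Lemma~\ref{lem.survive}. Suppose we could choose one point in each $Y_a$, $a \in \sigma$, so that all the chosen absolute values agree on $F$. Then the groups $Q_a$, $a \in \sigma$, would lie in a single inertia group, and (V2) would give $\sigma \in \Sigma'$.

Now let $\sigma \notin \Sigma'$. For $f \in F^*$, consider the closed subset of $\prod_{a \in \sigma} Y_a$ on which all the absolute values agree at $f$. We have just shown that these closed sets have empty intersection. By compactness, finitely many of them have empty intersection. We collect the corresponding elements $f$ for all $\sigma \notin \Sigma'$.

\smallskip
Put $Z = \phi(Y)$, $Z_a = \phi(Y_a)$ and $Z' = \phi(Y') = \bigcup_a Z_a$. These sets are compact. Let $X' \supset X$ be the geometric realization of $\Sigma'$.

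\smallskip
{\it Step 3. There is a continuous map $\psi \colon Z' \to X'$ such that $\psi \circ \phi$ and $\pi$ are homotopic as maps $Y' \to X'$.}

For $\epsilon > 0$ put $h_a(z) = \max(0, \epsilon - \operatorname{dist}(z, Z_a))$. By Step 2 and compactness, we can choose $\epsilon$ so small that $\{ a : h_a(z) > 0 \}$ is a simplex of $\Sigma'$ for every $z \in Z'$. Let $\psi(z)$ be the point of $X'$ whose barycentric coordinates are proportional to the $h_a(z)$.

For $y \in Y'$, let $\theta(y)$ be the point whose barycentric coordinates are proportional to the products $\pi(y)_a \cdot h_a(\phi(y))$. These products do not all vanish, since both factors are positive when $y \in Y_a$. The support of $\theta(y)$ is contained in the support of $\pi(y)$ and in that of $\psi(\phi(y))$. Hence straight-line homotopies in $X'$ join $\theta$ to $\pi$ and to $\psi \circ \phi$.

\smallskip
{\it Step 4. Conclusion.}

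By Step 1, the coordinates of any point of $Z$ span a subspace of $\bbR/\bbQ$ of dimension $\le \delta$ over $\bbQ$. So this point lies in an affine subspace of $\bbR^N$ of dimension $\le \delta$ which is defined over $\bbQ$. There are only countably many such subspaces.

Assume that $\delta < j$. Then $H^j(Z, Z') = 0$ by (T2), so every class in $\tilde H^{j-1}(Z')$ extends to $Z$. Choose $c' \in \tilde H^{j-1}(X')$ whose restriction $c$ to $X$ is non-zero. By Step 3 we have $\pi^* c = \phi^* \psi^* c'$ on $Y'$. Since $\psi^* c'$ extends to $Z$, the class $\pi^* c$ extends to $Y$. This contradicts Lemma~\ref{lem.transfer}, and Theorem~\ref{thm.crit} is proved.
\qed

\section{Proof of Theorem~\ref{thm1}(a) and (b)}
\label{sect.chess}

From now on $G = \Sym_n$, $V = k^n$ and $p = 2$. Enlarging $L$ cannot increase $\ed((\alpha_n)_L)$. So in parts (a) and (b) we may assume that $L/K_n$ is Galois with group in $\cC_m$.

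Let $s, j \ge 1$ be integers with $2s + 2j + 1 \le n$. Choose disjoint transpositions $e_1, \dots, e_s$, and $2j+1$ further letters $u_1, \dots, u_j, v_0, \dots, v_j$. Let $I$ be the set of transpositions $(u_i \, v_l)$. For $a \in I$ put
\begin{equation} \label{e.config}
Q_a = \langle e_1 a \rangle, \qquad P_a = \langle e_1, \dots, e_s, a \rangle, \qquad D_a = (\bbZ/2\bbZ) \wr \Sym_{s+1} .
\end{equation}
Here $D_a$ is the group of permutations that permute the $s+1$ pairs of letters moved by $e_1, \dots, e_s, a$ and fix all other letters.

\begin{lem} \label{lem.chess}
The $2$-configuration~\eqref{e.config} is $j$-essential.
\end{lem}

\begin{proof}
Suppose the transpositions in $\sigma \subset I$ are pairwise disjoint. Together with $e_1, \dots, e_s$ they generate a $2$-group, which is normalized by $D_a$ for every $a \in \sigma$. Hence $\sigma \in \Sigma$. If instead $\sigma$ contains two distinct transpositions $a$ and $b$ with a common letter, then $(e_1 a)(e_1 b) = ab$ has order $3$, and $\sigma \notin \Sigma'$.

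Thus $\Sigma = \Sigma'$ is the complex of sets of pairwise disjoint transpositions in $I$. This is the $j \times (j+1)$ chessboard complex; cf.~\cite{blvz}. It has dimension $j-1$, so it suffices to exhibit a non-zero reduced $(j-1)$-cycle. Take
\[ \sum_{\tau} \operatorname{sgn}(\tau) \, \bigl[ (u_1 \, v_{\tau(1)}), \dots, (u_j \, v_{\tau(j)}) \bigr], \]
where $\tau$ ranges over the permutations of $\{0, 1, \dots, j\}$. Distinct $\tau$ give distinct simplices, so this chain is non-zero. In its boundary, the faces obtained by omitting the $i$th vertex for $\tau$ and for $\tau \circ (0 \, i)$ cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(a)]
Put $s = m$ and $j = \lfloor (n-1)/2 \rfloor - m$. We must show that $d \ge j+1$. For $j < 0$ there is nothing to prove. For $j = 0$ we have $n > m$, so $\Sym_n \notin \cC_m$. Then $(\alpha_n)_L$ is not split, and $d \ge 1$.

Let $j \ge 1$. The simple group $\Alt_{m+1}$ does not embed in $\Sym_m$. So the image of $D_a^{[m]}$ in $\Sym_{m+1}$ contains $\Alt_{m+1}$, and there is a $g \in D_a^{[m]}$ with $g e_1 g^{-1} = a$. Hence $e_1 a \in [D_a^{[m]}, P_a]$. Now apply Lemma~\ref{lem.chess} and Theorem~\ref{thm.crit}(a).
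\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}(b)]
Let $D = \bbF_2^r \rtimes \GL_r(\bbF_2)$ act affinely on the first $2^r$ letters, and let $P = \bbF_2^r$. For $r = 3$ or $r \ge 5$, the simple group $\GL_r(\bbF_2)$ has no faithful permutation representation of degree less than $2^r - 1$; see~\cite[Theorem 5.2.2]{kl}. Therefore $D^{[m]}$ maps onto $\GL_r(\bbF_2)$, and $[D^{[m]}, P] = P$.

A non-zero translation is a product of $2^{r-1}$ disjoint transpositions. Put $\tau = (7\,8) \cdots (2^r{-}1 \;\, 2^r)$. Then there are conjugates $(D_1, P_1)$ and $(D_2, P_2)$ of $(D, P)$ with
\[ (1\,2)(3\,4)(5\,6)\,\tau \in P_1, \qquad (2\,3)(4\,5)(6\,1)\,\tau \in P_2 . \]
The product of these two elements has order $3$. With $I = \{1, 2\}$ and $Q_a = P_a$, both $\Sigma$ and $\Sigma'$ therefore consist of two points. This configuration is $1$-essential, and Theorem~\ref{thm.crit}(a) gives $d \ge 2$.
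\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.tower}]
Suppose that every step, except possibly $L_i/L_{i-1}$, is solvable or has degree $\le m$. Then $L_{i-1} \subset \Omega = K_n^{[m]}$. By hypothesis, $L_i$ is generated over $L_{i-1}$ by a root of a polynomial with coefficients in a subfield $F_0 \subset L_{i-1}$ with $\trdeg_k F_0 \le d$. Let $F$ be the splitting field of this polynomial over $F_0$. Then $L_t \subset (F\Omega)^{[m]}$.

Since $n > m \ge 4$, the Galois group of $f_n$ over $\Omega$ is $\Alt_n$. Its Galois group over $F\Omega$ is a normal subgroup of $\Alt_n$ lying in $\cC_m$, and so is trivial. Thus the homomorphism representing $(\alpha_n)_\Omega$ factors through $\Gal(F\Omega/\Omega) = \Gal(F/F \cap \Omega)$. It follows that $(\alpha_n)_\Omega$ descends to $F \cap \Omega$, so $\ed((\alpha_n)_\Omega) \le d$. The same inequality then holds over a finite Galois subextension of $\Omega/K_n$. Its group lies in $\cC_m$, and this contradicts the bound just established in the proof of Theorem~\ref{thm1}(a).
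\end{proof}

\section{Proof of Theorems~\ref{thm1}(c) and~\ref{thm2}}
\label{sect.sextic}

For the first inequality in Theorem~\ref{thm1}(c) we may assume that $n \ge 5$. Use~\eqref{e.config} with $s = 1$ and $j = \lfloor (n-3)/2 \rfloor$. Then $D_a$ is dihedral of order $8$, and $e_1 a \in [D_a, P_a]$. Lemma~\ref{lem.chess} and Theorem~\ref{thm.crit}(b) give $d \ge j$.

The second inequality follows from Theorem~\ref{thm.crit}(b) and the next lemma. The configuration used there comes from an apartment in the building of $\operatorname{Sp}_4(\bbF_2) \simeq \Sym_6$, but we verify its properties directly.

\begin{lem} \label{lem.octagon}
The group $\Alt_6$ contains a $2$-essential $2$-configuration in which every $D_a$ is a $2$-group and $Q_a = [D_a, P_a]$.
\end{lem}

\begin{proof}
Consider the following involutions $t_i$, indexed by $\bbZ/8\bbZ$:
\[ \begin{array}{llll}
t_0 = (12)(34), & t_1 = (12)(56), & t_2 = (15)(26), & t_3 = (15)(34), \\
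t_4 = (13)(45), & t_5 = (26)(45), & t_6 = (24)(56), & t_7 = (13)(24).
\end{array} \]
Consecutive ones commute, so $U_i = \langle t_i, t_{i+1} \rangle$ has order $4$. The centralizer $T_i$ of $t_i$ in $\Alt_6$ is dihedral of order $8$, with center and commutator subgroup $\langle t_i \rangle$. It contains $U_{i-1}$ and $U_i$ as non-central subgroups of index $2$. Hence both are normal in $T_i$, and $[T_i, U_{i-1}] = [T_i, U_i] = \langle t_i \rangle$.

Let $I$ consist of sixteen symbols $i^-, i^+$, and define
\[ (Q_{i^-}, P_{i^-}, D_{i^-}) = (\langle t_i \rangle, U_{i-1}, T_i), \qquad
(Q_{i^+}, P_{i^+}, D_{i^+}) = (\langle t_i \rangle, U_i, T_i). \]
The pair $\{ i^-, i^+ \}$ is an edge of $\Sigma$ because $T_i$ is a $2$-group. The pair $\{ i^+, (i+1)^- \}$ is an edge of $\Sigma$ because $U_i$ is normal in $\langle T_i, T_{i+1} \rangle$. So
\[ 0^-, \; 0^+, \; 1^-, \; 1^+, \; \dots, \; 7^-, \; 7^+, \; 0^- \]
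is a closed edge path $\gamma$ in $\Sigma$.

Give the vertices $i^\pm$ the label $\lfloor i/2 \rfloor \in \bbZ/4\bbZ$. The table shows the orbit lengths of $\langle t_i, t_l \rangle$ on the six letters, for all pairs whose labels differ by $2$.
\[ \begin{array}{c|cccccccc}
(i, l) & (0,4) & (0,5) & (1,4) & (1,5) & (2,6) & (2,7) & (3,6) & (3,7) \\ \hline
\text{orbits} & 5,1 & 3,3 & 3,3 & 5,1 & 5,1 & 3,3 & 3,3 & 5,1
\end{array} \]
None of these groups is a $2$-group. Thus no simplex of $\Sigma'$ has two vertices whose labels differ by $2$. The labelling is therefore a simplicial map from $\Sigma'$ to the boundary of a square. It takes $\gamma$ to a path that goes once around the square. Hence $\gamma$ is non-zero in $H_1(\Sigma'; \bbQ)$.
\end{proof}

This completes the proof of Theorem~\ref{thm1}. In particular, $\ed((\alpha_n)_L) \ge 2$ for $n \ge 6$ and every finite abelian extension $L/K_n$. The same holds for infinite abelian extensions, since a descent of $(\alpha_n)_L$ involves only finitely many elements of $L$. Theorem~\ref{thm2} now follows from the next proposition, which is a version of Klein's reductions.

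\begin{prop} \label{prop.klein}
Let $K/k$ be a field extension and $\beta \in H^1(K, \Sym_n)$, where $n \le 6$. There is a finite abelian extension $L/K$ such that $\ed(\beta_L) \le 1$ if $n \le 5$, and $\ed(\beta_L) \le 2$ if $n = 6$.
\end{prop}

\begin{proof}
Put $e = 2$ if $n \le 5$ and $e = 3$ if $n = 6$. Then $\Alt_n$ embeds in $\PGL_e(k)$, by way of the icosahedral group or the Valentiner group. Over an extension $K'/K$ of degree $\le 2$, the class $\beta$ comes from some $\beta' \in H^1(K', \Alt_n)$. The image of $\beta'$ in $H^1(K', \PGL_e)$ is a central simple algebra of degree $e$. It is a symbol algebra $(a, b)$ with $a, b \in (K')^*$; for $e = 3$ this is Wedderburn's theorem~\cite[Theorem 19.2]{kmrt}.

We split this algebra by an argument of Bass and Tate~\cite{bt}. Note that $(b, b) = (-1, b) = 0$ in the Brauer group, since $k \subset K$. So if one of $a$, $b$, $a/b$ lies in $K$, then the algebra is split by an $e$th root of that element. Otherwise $a, b$ is a $K$-basis of $K'$, and $\lambda a + \mu b = 1$ for some $\lambda, \mu \in K^*$. Then $(\lambda a, \mu b) = 0$, so $(a, b)$ is split by adjoining $e$th roots of $\lambda$ and $\mu$. In each case we obtain a splitting field $L \supset K'$ which is finite and abelian over $K$.

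Let $U \subset \bbP^{e-1}$ be the dense open subset on which $\Alt_n$ acts freely. The twist of $U$ by $\beta'_L$ is a dense open subset of $\bbP^{e-1}_L$, so it has an $L$-point. Equivalently, $\beta'_L$ is the fiber of the torsor $U \to U/\Alt_n$ over an $L$-point. Thus $\beta'_L$, and with it $\beta_L$, descends to the residue field of a point of $U/\Alt_n$. This field has transcendence degree $\le e - 1$.
\end{proof}

\begin{remark} \label{rem.open}
We do not decide Problem~\ref{prob}(ii) for $\Sym_6$ or $\Sym_7$. Every non-trivial perfect subgroup of $\Sym_7$ is simple. So $[D^{[4]}, P] = 1$ whenever $P$ is a normal $p$-subgroup of $D \subset \Sym_7$, and Theorem~\ref{thm.crit}(a) does not apply.

Our results show that the hypotheses of~\cite[Theorem 9.4]{cgr} fail. They do not decide its conclusions, that the maximal abelian and maximal solvable extensions of $K$ have cohomological dimension $\le 1$. Nor do they decide the question of Tits on splitting torsors under connected groups~\cite[Problem 1.2]{cgr}.
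\end{remark}

\end{document}
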